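\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\title{Riemannian manifolds not quasi-isometric to leaves in any
codimension: the critical dimension is four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\maketitle

\begin{abstract}
Every Riemannian manifold of bounded geometry and dimension at most three
is quasi-isometric to a leaf of a leafwise smooth foliation of a closed
topological manifold. In dimension four and above there are manifolds of
bounded geometry that are not quasi-isometric to a leaf of any topological
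foliation of a closed manifold, whatever the codimension. In particular,
the restriction to codimension one in Schweitzer's theorem on non-leaves
can be removed for every open $4$-manifold after stabilization by copies
of $S^2\times S^2$. In codimension one we strengthen his conclusion: every
open manifold of dimension at least three has metrics of bounded geometry
that do not even embed coarsely in a leaf.

\medskip
\noindent{\bf keywords:} non-leaf, geometry of leaves, topological
foliation, bounded asphericity property, Borsuk--Ulam theorem
\end{abstract}

CONTENTS

1. Introduction

2. Definitions and statements of results

3. Three-manifolds have the bounded asphericity property

4. Building a transversal

5. Closing up the foliation

6. Balloons that do not embed coarsely in codimension one

7. Balloons modeled on products of trees

8. Proofs of two lemmas

References.

\section{Introduction}

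A leaf of a foliation of a closed manifold inherits a metric of bounded
geometry, well defined up to quasi-isometry. Deciding which Riemannian
manifolds arise in this way is the metric form of a problem of Sondow
\cite{So}. Attie and Hurder \cite{AH} and Zeghib \cite{Z} found manifolds
with too many local patterns to be leaves of a $C^1$ foliation of any
codimension. Schweitzer \cite{Sc1,Sc2} proved that every open manifold of
dimension at least two has metrics of bounded geometry, of any possible
growth type, that are not quasi-isometric to leaves of $C^{2,0}$ foliations
of codimension one; see also Schmidt \cite{Sm}. On the positive side,
\'Alvarez L\'opez and Barral Lij\'o \cite{AB1,AB2} showed that bounded
geometry is the only restriction if the ambient space may be any compact
foliated space.

Between these results lie the foliations of manifolds with arbitrary
codimension and merely continuous holonomy. The entropy estimates of
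\cite{AH,Z} are not available for them, nor is Novikov's theorem, on which
\cite{Sc1,Sc2} rest. We determine the dimensions in which this class has
non-leaves.

\begin{thm}\label{main}
Let $(L_0,g_0)$ be a connected open Riemannian $p$-manifold of bounded
geometry.
\begin{enumerate}
\item[(a)] If $p\le 3$, there is a quasi-isometric diffeomorphism from
$(L_0,g_0)$ onto a leaf of a $C^{\infty,0}$ foliation of a closed
topological manifold.
\item[(b)] If $p\ge4$, let $L$ be the connected sum of $L_0$ with
infinitely many copies of $S^2\times S^{p-2}$, placed along a geodesic ray.
Then $L$ has a smooth metric of bounded geometry, with the growth type of
$g_0$, that is not quasi-isometric to a leaf of any topological foliation,
of any codimension, of a closed manifold.
\end{enumerate}
Hence non-leaves of bounded geometry exist in dimension $p$ if and only if
$p\ge4$.
\end{thm}

In codimension one, the obstructions in \cite{Sc1,Sc2} use the fact that a
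quasi-isometry is a diffeomorphism. The next theorem dispenses with that,
and with all smoothness of the foliation. It contains Theorem 1 of
\cite{Sc2} for $p\ge3$.

\begin{thm}\label{coarse}
Let $(L,g_0)$ be a connected open Riemannian manifold of bounded geometry
and dimension $p\ge3$. Then $L$ has a smooth metric of bounded geometry,
with the growth type of $g_0$, such that no neighborhood of an end embeds
coarsely in a leaf of a codimension one topological foliation of a closed
manifold of any dimension.
\end{thm}

Theorem \ref{main} has two limitations. In part (a) the leaves are smooth,
but we do not produce a smooth structure on the ambient manifold in which
they are smoothly immersed. Part (b) does not decide whether $\R^4$ itself
carries such a metric.

Both parts come from one observation. A loop that bounds a disk of bounded
size in its leaf has trivial holonomy on a transversal of definite size.
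A $4$-manifold can contain the $2$-skeleton of a complex of any dimension
$n$, and we show that the resulting relations can force the codimension to
be at least $n$. In a $3$-manifold, the sphere theorem lets us describe
these relations by a complex of dimension four. From that complex we build
a finite-dimensional transversal.

Section \ref{defs} reduces Theorem \ref{main}(a) to three propositions,
proved in Sections \ref{three}--\ref{closing}. Theorem \ref{coarse} is
proved in Section \ref{codimone}, and Theorem \ref{main}(b) in Sections
\ref{trees} and \ref{lemmas}. The last two results use Schweitzer's method
of inserting balloons.

\section{Definitions and statements of results}\label{defs}

A Riemannian manifold has {\bf bounded geometry} if it is complete, its
sectional curvature is bounded, and its injectivity radius is positive.
A foliation is of class $C^{\infty,0}$ if it has an atlas whose coordinate
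changes are smooth along plaques, with all these derivatives continuous.
On a closed foliated manifold we measure distance in a leaf by the length
of the shortest chain of plaques from a finite regular atlas. Up to
quasi-isometry, this is the distance given by any continuous leafwise
Riemannian metric.

\begin{defn}
A homeomorphism $f$ is a {\bf quasi-isometry} if, for some $C$,
$$C^{-1}d(x,y)-C\le d(fx,fy)\le C\,d(x,y)+C .$$
A map $f$, not necessarily continuous, is a {\bf coarse embedding} if
$d(fx,fy)$ lies between two nondecreasing unbounded functions of $d(x,y)$.
\end{defn}

A simplicial complex $E$ is {\bf uniform} if it is connected and its vertex
degrees are bounded. The ball $B_E(v,r)$ is the full subcomplex on the
vertices at most $r$ edges from $v$. Balls of a given radius fall into
finitely many isomorphism classes. Whenever we make a choice in such balls,
we make it once for each class, so that the result has bounded complexity.
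We call this the {\bf finiteness principle}.

A space is {\bf good} if each component has the homotopy type of a $K(G,1)$
with $G$ countable and left-orderable. Attaching $1$-cells preserves
goodness, since free products of left-orderable groups are left-orderable.
A compact connected orientable irreducible $3$-manifold with nonempty
boundary is good, by the sphere theorem and \cite[Theorem 1.1]{BRW}.

\begin{defn}\label{BAP}
A uniform complex $L$ has the {\bf bounded asphericity property} if there
are uniform complexes $L=E_0\subset E_1\subset\cdots$ and an integer $d$
such that
\begin{enumerate}
\item the vertices of $\bigcup E_k$ split into $d$ sets, none of which
contains both ends of an edge;
\item for all $k,r$ there are $k'\ge k$ and $r'\ge r$ such that, for every
vertex $v$ of $E_k$, the inclusion $B_{E_k}(v,r)\to B_{E_{k'}}(v,r')$
factors up to homotopy through a good space.
\end{enumerate}
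\end{defn}

Color the vertices of $L$ with finitely many colors, so that distinct
vertices at distance at most $2$ have different colors. The {\bf star type}
of a vertex $y$ consists of its color and the color sets of the simplices
containing it.

\begin{defn}\label{model}
A {\bf transverse model} of the colored complex $L$ consists of a
topological manifold $T$, an injection $y\mapsto\hat y$ of the vertices
into $T$ whose image has compact closure $K$, and a map $h_a$ for each
color $a$, with the following properties.
\begin{enumerate}
\item The star type extends to a locally constant function on a
neighborhood of $K$. The map $h_a$ is continuous, takes values in $T$, and
is defined at the points near $K$ whose star type involves $a$.
\item If $y'$ has color $a$ and is equal or adjacent to $y$, then
$h_a(\hat y)=\hat y'$.
\item Near a point of $K$ of color $a$ we have $h_a={\rm id}$, and
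$h_ch_b=h_c$ whenever $\{a,b,c\}$ is a color set in its star type. Here
$a,b,c$ need not be distinct.
\end{enumerate}
\end{defn}

\begin{prop}\label{P1}
If a uniform complex is an orientable $3$-manifold, its barycentric
subdivision has the bounded asphericity property.
\end{prop}

\begin{prop}\label{P2}
A complex with the bounded asphericity property has a transverse model for
every coloring as above.
\end{prop}

\begin{prop}\label{P3}
If a uniform complex is a manifold of dimension at most $3$ and has a
transverse model, it is quasi-isometric to a leaf of a $C^{\infty,0}$
foliation of a closed manifold.
\end{prop}

\step{Proof of Theorem \ref{main}(a).}
A manifold of bounded geometry is bi-Lipschitz homeomorphic to a uniform
complex \cite{At,Bow}. Let $L$ be the barycentric subdivision of such a
complex for $L_0$. If $L$ is orientable, it has a transverse model by
Propositions \ref{P1} and \ref{P2}. For $p<3$ we apply Proposition \ref{P1}
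to the product with a torus, noting that Definition \ref{BAP} passes to
connected subcomplexes.

If $L$ is not orientable, name the two lifts of each vertex $y$ to the
orientation cover $y_+$ and $y_-$. Give them the colors $(a,+)$ and $(a,-)$,
where $a$ is the color of $y$, and take a model $T$ of the cover. Put
$\hat y=(\hat y_+,\hat y_-)\in T\times T$. Let $h_a(u,v)$ be
$(h_{(a,+)}u,h_{(a,-)}v)$ if the star type of $u$ involves $(a,+)$, and
$(h_{(a,+)}v,h_{(a,-)}u)$ otherwise. This is a model of $L$.

Proposition \ref{P3} now gives a quasi-isometry from $L_0$ onto a leaf.
In dimension at most $3$, homeomorphisms of smooth manifolds can be
uniformly approximated by diffeomorphisms \cite{Mu}. \qed

\section{Three-manifolds have the bounded asphericity property}\label{three}

Call a uniform complex $P$ a {\bf wired manifold} if it is the union of an
orientable $3$-manifold $M_P$ without boundary, possibly disconnected or
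empty, and a graph that meets $M_P$ in vertices.

\begin{lem}\label{surgery}
Given a wired manifold $P$ and a radius $r$, there are a wired manifold
$P'$, a radius $r'$, and a simplicial map $f$ from an iterated barycentric
subdivision of $P$ to $P'$, boundedly many to one on vertices, such that
each restriction $B_P(v,r)\to B_{P'}(fv,r')$ factors up to homotopy through
a good space.
\end{lem}

\noindent{\bf Proof.}
Let $N_v$ be a regular neighborhood in $M_P$ of $B_P(v,r)\cap M_P$. By
Kneser's theorem \cite{He}, cutting $N_v$ along finitely many disjoint
spheres and capping them gives irreducible manifolds. Let $R_v$ be the union
of collars of these spheres and the pieces that become closed. Then
$\partial R_v$ consists of spheres, and capping them in $N_v\sm\Int R_v$
gives a good space. The {\bf weight} of a surface in general position is
the number of its points on the $1$-skeleton. By the finiteness principle,
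all the spheres in the $\partial R_v$ may be taken to have weight at most
some $w$.

We make these spheres disjoint by exchanging disks of least weight, as in
normal surface theory \cite{JR}. The result will be a family $\mathcal S$
of disjoint spheres of bounded complexity, together with compact
submanifolds $R_v^*$ bounded by members of $\mathcal S$, such that
\begin{quote}
$(*)$ the inclusion of $R_v$ is homotopic to a composition
$R_v\to R_v^*\cup(1\text{-cells})\to P$ whose second map is the inclusion on
$R^*_v$, with all maps and homotopies staying a bounded distance from $v$.
\end{quote}
We start from $R_v^*=R_v$. Apart from small isotopies, the only operation
is surgery on a member of a disjoint family, along a disk that meets the
family only in its boundary. If the sphere lies in $\partial R_v^*$, then
$R_v^*$ gains a $2$-handle or loses a $1$-handle. In either case the
factorization in $(*)$ persists. We use surgery in two ways.

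First, two transverse disjoint families of spheres of weight at most $w$,
meeting in finitely many circles, can be made disjoint. Among the disks on
these spheres bounded by intersection circles, take one of least weight
that is minimal under inclusion, and call it $D$. Its interior misses the
other family. Surger the sphere $S$ of the other family that contains
$\partial D$. Each half of $S$ weighs at least as much as $D$, so neither
new sphere weighs more than $S$. The number of intersection circles drops,
and we repeat.

Second, we can bound diameters. In each tetrahedron take a sphere parallel
and close to the boundary, and surger along its intersection circles with
the family, innermost first. No weight increases. Afterwards each member
either lies in a tetrahedron or is cut into disks by the $2$-skeleton. In
the latter case it meets the $2$-skeleton in a connected set. So every
member has diameter at most $w+2$.

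Now split the vertices of $P$ into finitely many sets, each with mutual
distances greater than $2(r+w+10)$. Begin with $\mathcal S=\emptyset$ and
treat the sets in turn. For every $v$ in the current set, make
$\partial R_v$ disjoint from $\mathcal S$ by the first procedure and add the
resulting spheres to $\mathcal S$. Then apply the second procedure. The
first procedure takes place near $\partial R_v$ and the spheres that meet
it, so different $v$ do not interfere. Each round enlarges each $R^*_v$ by
a bounded distance. It also keeps the complexity bounded, by the finiteness
principle. (Here $N_v$ and $R_v$ may be chosen anew for each local
configuration, since only the bound $w$ matters.) There are finitely many
rounds, so $(*)$ holds.

To obtain $P'$, replace a collar $S\times[-1,1]$ of each $S\in\mathcal S$ by
two cones whose vertices are joined by an edge. Then collapse to a point
each closed component of the new manifold that comes from a region inside
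some $R_v^*$. These components are disjoint and of bounded size. Hence $P'$
has a uniform triangulation, and the natural map $f:P\to P'$ has a
simplicial approximation of the required kind.

The map $f$ sends $R_v^*$ into a graph. By $(*)$, its restriction to $R_v$
factors up to homotopy through a graph $\Gamma$, within a bounded ball. So
$f|N_v$ factors through $N_v\cup_{R_v}\Gamma$. Maps from $2$-spheres to
$\Gamma$ are null-homotopic, so this space is homotopy equivalent to the
capped pieces and $\Gamma$, joined by $1$-cells. It is good, and remains so
when the rest of $B_P(v,r)$, a graph, is attached. \qed

\step{Proof of Proposition \ref{P1}.}
Let $E_0=P_0$ be the given manifold. Suppose the uniform complex $E_k$
deformation retracts onto a wired manifold $P_k$, that the tracks have
bounded diameter, and that the images of simplices have bounded diameter in
$P_k$. Choose $r$ so that every $k$-ball of $E_k$ is retracted into an
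$r$-ball of $P_k$. Let $f:P_k\to P_{k+1}$ be given by Lemma \ref{surgery}.
Form $E_{k+1}$ by attaching to $E_k$ a product $P_k\times[0,1]$, triangulated
so as to pass from $P_k$ to its subdivision, and then the simplicial mapping
cylinder of $f$.

The inductive hypothesis persists. Each $k$-ball of $E_k$ maps into a
bounded ball of $E_{k+1}$ through a good space, which gives condition 2 of
Definition \ref{BAP}. All the $E_k$ have dimension at most $4$, so their
barycentric subdivisions also satisfy condition 1, with $d=5$. \qed

\section{Building a transversal}\label{transversal}

In this section we prove Proposition \ref{P2}. As in \cite{AB2}, the local
patterns of $L$ form a totally disconnected compact set $K$ on which the
maps $h_a$ act. The problem is to extend them to a manifold without losing
the relations. We attach to $K$ a finite-dimensional polyhedron on which
they still act, then thicken it and take a double. The first lemma provides
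the pieces of the polyhedron.

\begin{lem}\label{observers}
Let $L$ have the bounded asphericity property, and let $m\ge1$. There is a
set of {\bf observers} $o$, each with a subcomplex $B_o\subset L$ of bounded
size, a countable left-orderable group $G_o$, a $G_o$-valued $1$-cocycle
$g_o$ on $B_o$, and a {\bf slot} in $\{1,\dots,2d\}$. Each vertex lies in
boundedly many $B_o$. For each vertex $y$ there are finite complexes
$V^0(y)\subset\dots\subset V^m(y)$, with a base vertex in $V^0(y)$, such that:
\begin{enumerate}
\item[(a)] The vertices of $V^m(y)$ are pairs $(o,g)$, where $g\in G_o$ and
$B_o$ contains the star of $y$. The vertices of a simplex have different
slots.
\item[(b)] For $l<m$ and $y'$ adjacent to $y$, the map
$(o,g)\mapsto(o,g_o(y',y)g)$ sends $V^l(y)$ simplicially into $V^{l+1}(y')$.
\item[(c)] For $l<m$, the inclusion $V^l(y)\to V^{l+1}(y)$ is null-homotopic.
\end{enumerate}
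Only finitely many groups, cocycle values and elements $g$ occur.
\end{lem}

\noindent{\bf Proof.}
We choose increasing complexes $F_0=L,F_1,\dots,F_m$ among the $E_k$, and
radii $0=\rho_0\le\dots\le\rho_m$. An observer of stage $i$ is a pair
$o=(i,v)$, where $v$ is a vertex of $F_i$. Its slot records the parity of $i$
and the set containing $v$ in Definition \ref{BAP}. Let
$C_o=B_{F_i}(v,\rho_i+m+2)$ and $B_o=C_o\cap L$. The inclusion of $C_o$ in a
larger ball $C_o'$ factors through a $K(G_o,1)$. This gives a cocycle $g_o$
on $C_o$ such that edge paths with the same ends and the same product are
homotopic in $C'_o$.

Let $\alpha$ be an edge path in $F_i$ from $y$ to a vertex of a simplex
$\sigma$. For $v\in\sigma$, let $\alpha_v$ be $\alpha$ followed by the edge to
$v$. Put
$$\sigma_i(\alpha)=\{((i,v),\,g_{(i,v)}(\alpha_v)) : v\in\sigma\}.$$
The complex $V^l(y)$ is generated by the simplices $\sigma_i(\alpha)$ for
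$i\le l$ and $\sigma_i(\alpha)\cup\sigma_{i+1}(\alpha)$ for $i<l$, where
$\alpha$ has length at most $\rho_i+l$. Its base vertex is $((0,y),1)$.
Then (a) and (b) hold, and the finiteness principle gives the last
assertion.

Given stage $i$, we choose the next stage as follows. Take balls
$A_y\subset A_y'$ about $y$, with radii and ambient complexes independent of
$y$, such that $A_y$ contains $C'_o$ for every $o$ of stage $i$ with
$y\in C_o$, and $A_y\to A'_y$ factors through a good space. Let $F_{i+1}$ be
the ambient complex of $A_y'$. Lifting paths maps the stage $i$ part of
$V^m(y)$ simplicially to the universal cover $\tilde A_y$. The map
$\tilde A_y\to\tilde A'_y$ factors through a contractible space. So the
composite is null-homotopic within a ball about the base point of
$\tilde A'_y$, whose radius is bounded by the finiteness principle. Take
$\rho_{i+1}$ larger than this radius and than the diameter of $A'_y$.

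The $\rho_{i+1}$-ball of $\tilde A'_y$ then maps simplicially to $V^{i+1}(y)$:
the class of a path $\alpha$ ending at $v$ goes to
$((i+1,v),g_{(i+1,v)}(\alpha))$. Hence the rule
$\sigma_i(\alpha)\mapsto\sigma_{i+1}(\alpha)$ defines a simplicial map $f_i$ on
the stage $i$ part, and $f_i$ is null-homotopic in $V^{i+1}(y)$.

For $j\le l+1$, let $\Phi_j:V^l(y)\to V^{l+1}(y)$ use the $f_i$ to raise all
vertices of stage less than $j$ to stage $j$. Then $\Phi_0$ is the inclusion,
$\Phi_j$ and $\Phi_{j+1}$ are contiguous, and $\Phi_{l+1}=f_l\Phi_l$ is
null-homotopic. This proves (c). \qed

\step{Patterns.}
For each $j\ge1$ apply the lemma with $m=j+2d$. We say that the resulting
observers, complexes $V^l_j(y)$ and base vertices $*_j(y)$ have {\bf level}
$j$. For odd $j$ add $2d$ to the slots, so that there are $N=4d$ slots in all.

We choose inductively finite partitions of the vertices of $L$, writing
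$[y]_j$ for the class of $y$ in the $j$th partition. Give the observers of
level $j$ labels from a finite set, so that two observers whose complexes
$B_o$ meet have different labels. The {\bf type} $\theta$ of $o$ consists of
its level $j=j(\theta)$, its label, slot and group, and the complex $B_o$ with
its cocycle, each vertex $y$ being named $[y]_j$. Each level has finitely
many types.

From now on we write the vertex $(o,g)$ of $V_j^l(y)$ as $(\theta,[y]_j,g)$.
This does not change any one complex. But the complexes for different $y$
may now share simplices, and only finitely many different ones occur at each
level. We can therefore require:
\begin{enumerate}
\item[(i)] $[y]_1$ determines the star type of $y$, and the $j$th vertex of $L$
is alone in its class at level $j$.
\item[(ii)] If $o$ has level $j$ or $j+1$, the vertices of $B_o$ have distinct
classes at level $j$.
\item[(iii)] $[y]_{j+1}$ determines $[y]_j$, the level $j$ classes of the
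neighbors of $y$, all the $V_j^l(y)$, and $*_j(y)$.
\end{enumerate}
Let $K$ be the inverse limit of the partitions, embedded in $\R$. The
vertices of $L$ inject into $K$ with dense image. Passing to the vertex of
color $a$ in the star extends to a continuous map $\nu_a$, defined on a
closed and open subset of $K$. For each class $b$ choose a point
$\lambda(b)\in K$ in it and an integer $n(b)$, with $n$ injective.

\step{The polyhedron.}
Let $S^l_j(y)$ be the join $V^l_j(y)*V^l_{j+1}(y)$, and put
$$S=\bigcup_{y,\ j\ge1}S_j^{j+2d}(y),\qquad S'=\bigcup_{y,\ j\ge2}S^j_j(y).$$
Let $W$ be the image of $S$ under $(\theta,b,g)\mapsto\theta$. A simplex has at
most $N$ vertices. Realize $W$ in the half-space $w_1>0$ of $\R^{2N}$, with
vertices in general position converging to $0$. Let $t_\theta$ be the
barycentric coordinates on $W$. Let $\chi_\theta$ be the functions
$\max(t_\theta-\frac1{2N},0)$, normalized to have sum $1$, and put
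$r_\theta=2^{-j(\theta)}\chi_\theta$. The level of a point is
$\sum t_\theta j(\theta)$. Extend all these functions to a neighborhood of $W$
by a retraction.

The group $G_\theta\times\Z$ is countable and left-orderable. So it acts on
$\R$, with support in $[-1,1]$, freely on the orbit of $0$. Let $A$ be the
half-space $w_1\ge0$ in $\R\times\R^{2N}\times\R^N$, with coordinates
$(\lambda,w,u)$, and regard $K$ as $K\times0\times0\subset\partial A$. Define
$\iota:S\to\Int A$ by sending $s=\sum t_\theta\,(\theta,b_\theta,g_\theta)$ to
$$w=\sum t_\theta\theta,\qquad \lambda=\sum\chi_\theta(w)\lambda(b_\theta),\qquad
u_{{\rm slot}(\theta)}=r_\theta(w)\,\big((g_\theta,n(b_\theta))\cdot0\big),$$
with $0$ in the unused slots. The sets $Z=\iota(S)$ and $Z'=\iota(S')$ are
closed in $A\sm K$, and their points approach $K$ as the level grows.
Moreover,
\begin{quote}
$(**)$ $\iota(s)$ determines all $t_\theta$, the $b_\theta$ with $t_\theta>0$,
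and the $g_\theta$ with $\chi_\theta>0$.
\end{quote}
Indeed, $w$ and $u$ give $g_\theta$ and $b_\theta$ when $\chi_\theta>0$. All the
$b_\theta$ are classes of one vertex $y$ at two consecutive levels, so one of
them determines the others by (ii) and (iii).

\step{The maps $h_a$.}
Take a simplex of $S^l_j(y)$, and let $y'$ be the vertex of color $a$ in the
star of $y$. For each type $\theta$ in the simplex, let $b_\theta$ and
$b'_\theta$ be the classes of $y$ and $y'$ at its level. Put
$\gamma_\theta=(g_o(y',y),\,n(b'_\theta)-n(b_\theta))$. Both $b'_\theta$ and
$\gamma_\theta$ depend only on $\theta$, $b_\theta$ and $a$. Define
$h_a(\lambda,w,u)=(\lambda',w,u')$ by
$$\lambda'=\lambda+\sum\chi_\theta(w)\big(\lambda(b'_\theta)-\lambda(b_\theta)\big),
\qquad u'_{{\rm slot}(\theta)}=
r_\theta(w)\,\gamma_\theta\big(u_{{\rm slot}(\theta)}/r_\theta(w)\big).$$
The unused slots, and those with $r_\theta(w)=0$, are left unchanged. This map
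is continuous, as in the Alexander trick.

If $t_\theta(s)=0$, then $\chi_\theta$ vanishes near $\iota(s)$. So by $(**)$ the
germ of $h_a$ at $\iota(s)$ depends only on the point $\iota(s)$. The star type
of $y$ also depends only on this point, and is locally constant on $Z\cup K$.
The images of the simplices form a locally finite closed cover of $Z$. Hence
the germs define a map $h_a$ on a neighborhood of the part of $Z$ whose star
type involves $a$.

By (b), $h_a$ sends $\iota S_j^l(y)$ into $\iota S^{l+1}_j(y')$ for $l\le j$. Since
the $g_o$ are cocycles, the relations of Definition \ref{model} hold on a
neighborhood of $Z'$. Also $h_a(z)\to\nu_a(k)$ when $z\in Z'$ tends to $k\in K$.

\step{A deformation into a forest.}
Let $\Lambda\subset S$ be the graph whose edges join $*_j(y)$ to $*_{j+1}(y)$.
By (iii), each vertex has at most one neighbor of lower level. For a class
$b$ of level $j\ge2$, the vertices $*_i(y)$ with $y\in b$ and $i\ge j-1$
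therefore span a tree $\Lambda_b$. As $b$ shrinks to $k\in K$, so does
$\iota\Lambda_b$. For fixed $b\ni k$, every point of $\Lambda$ whose image is
close enough to $k$ lies in $\Lambda_b$.

The complexes $V^l_j(y)$ have dimension less than $2d$. By (c) and induction
over skeleta, there is a contraction $c(\cdot,\tau)$ of $V_j^j(y)$ to $*_j(y)$
that moves each $V^l_j(y)$ inside $V_j^{l+2d}(y)$. Choose it to depend only on
$[y]_{j+1}$. Write a point of $S_j^j(y)$ as $(1-t)x+tx'$, with $x$ of level
$j+1$ and $x'$ of level $j$. At time $\tau\in[0,1]$ move it to
$$\begin{array}{ll}
(1-t-\tau)\,x+(t+\tau)\,c\big(x',\frac{\tau}{t+\tau}\big)&\text{if }t+\tau\le1,\\[4pt]
(t+\tau-1)\,{*_{j-1}(y)}+(2-t-\tau)\,c\big(x',\frac{1-t}{2-t-\tau}\big)&\text{if }t+\tau\ge1.
\end{array}$$
The point $x$ determines $c$, and $x'$ determines $*_{j-1}(y)$. For $t=0$ or $1$
the track is the segment to the base vertex one level down. So these formulas
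define a deformation of $S'$ into $\Lambda$.

Precede it by the linear homotopy from the weights $t_\theta$ to the weights
$\chi_\theta$. A weight that is at most $\frac1{2N}$ stays so during this
homotopy. By $(**)$, the whole deformation descends to a homotopy
$H_\tau:Z'\to Z$ from the inclusion to $\iota\pi$, where $\pi:Z'\to\Lambda$ is
continuous. It moves $\iota S^l_j(y)$ inside
$\iota S_j^{l+2d}(y)\cup\iota S_{j-1}^{l+2d}(y)$ for $l<j$. The tracks of points
near $k\in K$ stay near $k$.

Since $\Lambda$ is an ANR and $\Int A$ is convex, $\pi$ and $H$ extend to a
bounded open neighborhood $\Omega\subset\Int A$ of $Z'$, with $H_0$ the inclusion
and $H_1=\iota\pi$. Call the maps $h_a$ and $H_\tau$ {\bf moves}. If $\Omega$ is
thin enough, the following hold on it. The relations among the $h_a$ are valid.
Moves change the level by at most $3$. The level tends to infinity exactly when
$z\to K$. Finally, $h_az\to\nu_ak$ and $H_\tau z\to k$, uniformly in $\tau$, as
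$z\to k$.

\begin{lem}\label{depth}
There is a continuous $D:A\sm K\to[0,1]$, equal to $0$ outside $\Omega$ and to
$1$ on $\iota\Lambda$ near $K$, such that $D(\phi z)\ge D(z)-o(1)$ as
$z\in\Omega$ tends to $K$, uniformly over the moves $\phi$.
\end{lem}

\noindent{\bf Proof.}
Fix $m$ and take $J\ge(2d+1)m+2$. For $0\le i\le m$, let $Y_i\subset Z'$ be the
union of the $\iota S_j^{2di}(y)$ with $j\ge J-i$. Moves send $Y_i$ into
$Y_{i+1}$. By downward induction choose neighborhoods $U_i\subset\Omega$ of
$Y_i$, closed in $A\sm K$, such that all moves, including $H_0$, send $U_i$ into
$\Int U_{i+1}$. For $i<m$ let $f_i$ be a Urysohn function equal to $1$ on $U_i$
and $0$ outside $U_{i+1}$. Let $D_m$ be the average of the $f_i$.

If $f_i(z)>0$ and $i+2<m$, then $f_{i+2}(\phi z)=1$. Hence
$D_m(\phi z)\ge D_m(z)-2/m$. Also $D_m=1$ on $\iota\Lambda$ at levels above $J$.
Put $D=\sum\psi_mD_m$, where $(\psi_m)$ is a partition of unity by compactly
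supported functions of the level, at most two of them nonzero at any point.
Choose their Lipschitz constants to tend to $0$. For $m\ge2$, place the support
of $\psi_m$ above the number $J$ used for $D_m$. \qed

\step{Doubling.}
We use the following known result. Let $X$ be a finite-dimensional compact
metric space, and $X^\circ$ a dense open subset that is an open manifold of
dimension at least $5$. Suppose every neighborhood $U$ of a point of
$X\sm X^\circ$ contains a neighborhood $U'$ such that all maps of spheres into
$U'\cap X^\circ$ are null-homotopic in $U\cap X^\circ$. Then $X$ is an ANR and
$X\sm X^\circ$ is a $\mathcal Z$-set, by Bestvina and Mess
\cite[Proposition 2.1]{BM} (see also \cite[Theorem B.1]{BH}). Therefore the
double of $X$ along $X\sm X^\circ$ is a manifold, by Ancel and Guilbault
\cite{AG}. Farrell and Lafont \cite{FL} use a similar device to obtain group
actions on manifolds.

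Let $Q\subset A$ be a large cube that contains $\Omega$ in its interior and has
$K$ inside a face. Put
\begin{align*}
X&=\{(z,r)\in Q\times[-1,1] : z\in K\text{ or }r\le D(z)\},\\
X^\circ&=\{(z,r): z\in\Int Q,\ -1<r<D(z)\}.
\end{align*}
Then $X$ is compact. The set $X^\circ$ is dense, because $\iota\Lambda$
accumulates at every point of $K$. Away from $K\times[-1,1]$, the space $X$ is
a manifold with boundary whose interior is $X^\circ$.

Consider a sphere in $X^\circ$ close to $(k,r_0)$. If $r_0\le0$, move it
vertically to a constant height in $(-1,0)$ near $r_0$ and contract it linearly.
If $r_0>0$, it lies over $\Omega$. Lower it to a constant height $r_0-\epsilon$
and apply $H$. By Lemma \ref{depth} it stays in $X^\circ$, provided it was close
enough to $(k,r_0)$ in terms of $\epsilon$. Then contract it in a small tree
$\iota\Lambda_b$, over which $D=1$. The criterion is satisfied, so the double $T$
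of $X$ is a manifold.

Identify $K$ with $K\times\{\frac12\}\subset T$. Near this set define
$$h_a(z,r)=\big(h_az,\ r+D(h_az)-D(z)\big),\qquad h_a(k,r)=(\nu_ak,r).$$
In the first formula $D(z)\ge r>\frac14$, so $z\in\Omega$. By Lemma \ref{depth},
$h_az\in\Omega$ too. Applying the lemma to the inverse move as well shows that
$D(h_az)-D(z)\to0$ as $z\to K$. Thus $h_a$ is continuous. It preserves $X^\circ$
and its complement, so it extends to the double, and it satisfies the required
relations. This proves Proposition \ref{P2}. \qed

\section{Closing up the foliation}\label{closing}

\noindent{\bf Proof of Proposition \ref{P3}.}
We first smooth $L$ so that the structure on an open star depends only on its
star type, following \cite[\S3.10]{Th}. Regular Euclidean simplices give a flat
structure off the codimension two skeleton. Around each open simplex of
codimension two, rescale the total angle to $2\pi$. In dimension three, a small
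punctured ball about a vertex is now the product of an interval and a smooth
$2$-sphere. Identify this sphere with the round one, once for each star type,
and cone.

\step{An open foliated manifold.}
Let $\Delta$ be the simplex spanned by the colors. A star type $\tau$ determines
an open star $\St_\tau\subset\Delta$. Call a color $a$ {\bf heavy} at $b\in\Delta$
if the coordinate $b_a$ is at least $1/(p+1)$, where $p=\dim L$. Let $O'$ be an
open neighborhood of $K$ on which the relations hold, and $O$ a much smaller one.
Consider the pairs $(b,u)$ such that $u\in O'$, $b\in\St_{\tau(u)}$, and
$h_a(u)\in O$ for every $a$ heavy at $b$. They form an open subset of
$\bigsqcup\St_\tau\times T$. Identify $(b,u)$ with $(b,h_au)$ whenever $b_a>0$.

Some color is always heavy. So if $O$ is small, each such $u$ is close to a point
$\hat y$ of the same star type, and $(b,h_au)$ is again one of our pairs. The
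relations show that this is an equivalence relation, given by homeomorphisms
between open sets. The quotient $U$ is Hausdorff: $b$ is continuous on it, and
where $b_a>0$ the continuous function $h_au$ separates points with the same $b$.

Thus $U$ is a manifold with a $C^{\infty,0}$ foliation $\mathcal F$. The points
with $u\in K$ form a compact saturated set $\mathcal K$. Those with $u$ of the
form $\hat y$ form a leaf, which is a quasi-isometric copy of $L$.

\step{A closed one.}
Multiplying $T$ by a Euclidean space if necessary, we may assume $\dim U\ge6$.
Then $U$ has a handle decomposition \cite[Essay III]{KS}, so $\mathcal K$ lies in
the interior of a compact codimension zero submanifold $U_0$. Using partitions of
unity, choose $C^{\infty,0}$ maps $\varphi:U\to\R^n$ and $\epsilon:U\to[0,1]$ such
that $\varphi$ immerses the leaves near $U_0$, while $\epsilon$ has compact support
in $\Int U_0$ and equals $1$ on $\mathcal K$.

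The group of maps $x\mapsto\alpha x+\beta$ of $\R^n$, with $\alpha>0$, is a group of
isometries of hyperbolic $(n+1)$-space. So it acts locally freely on the right on
the frame bundle $Q$ of a closed hyperbolic manifold, which exists by \cite{Bor}.
Let $(\alpha,\beta)^\#$ denote the vector field on $Q$ given by an element of its
Lie algebra $\R\times\R^n$. On $U_0\times Q$ consider the plane field
$$\big\{\big(\epsilon v,\ (d\epsilon(v),d\varphi(v))^\#\big): v\in T\mathcal F\big\}.$$
It has rank $p$ everywhere. Where $\epsilon>0$, it is tangent to the graphs of the
maps $z\mapsto q\cdot a(z)$ along leaves, where $a(z)$ is the map
$x\mapsto\epsilon(z)x+\varphi(z)$. Indeed, $a^{-1}da=(d\epsilon,d\varphi)/\epsilon$.
Over an open part of a plaque where $\epsilon=0$, it is tangent to the orbits of
groups of translations in the fibers $Q$. By continuity it is involutive over every
plaque. The Frobenius theorem, with the transverse coordinate as a continuous
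parameter, gives a $C^{\infty,0}$ foliation.

Near $\partial U_0$ this foliation is a continuous family of foliations of the
fibers, by orbits of the groups $d\varphi(T_z\mathcal F)$. Use the same family over
a second copy of $U_0$. We obtain a $C^{\infty,0}$ foliation of the product of $Q$
with the double of $U_0$. A leaf over $L$ is a graph contained in the compact set
$\mathcal K\times Q$, so it projects to $L$ by a quasi-isometry. \qed

\section{Balloons that do not embed coarsely in codimension one}\label{codimone}

We recall the construction of \cite[\S4]{Sc2}. Take a sequence of closed
$p$-manifolds with uniformly bounded geometry, the {\bf balloons}. Form their
connected sum with an open manifold of bounded geometry, using necks of a fixed
width at points tending to infinity. The result has bounded geometry. Its growth
type is unchanged if the points recede fast enough. It suffices that the first $i$
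balloons have less total volume than the ball about a base point that reaches
halfway to the $i$th point.

Next we fix notation for a foliation of codimension $q$ of a closed manifold.
Choose finitely many charts $U_a$, each a product of intervals $(-4,4)$, such that a
plaque of one meets at most one plaque of another. Let $U_a(r)$ be the product of
the intervals $(-r,r)$, and assume that the $U_a(1)$ cover the manifold. An
{\bf $r$-plaque} is a plaque of some $U_a(r)$. We identify plaques with their
transverse coordinates, placed in widely separated cubes of $\R^q$. The transverse
coordinate changes $h_{ba}$ are then homeomorphisms between open subsets of $\R^q$.

An {\bf $r$-chain} is a sequence of $r$-plaques in which consecutive ones meet. Its
{\bf word} is the corresponding composition of the $h_{ba}$. There are finitely many
words of a given length. By compactness, if $r\le3$, the word of an $r$-chain of
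bounded length defines an $(r+1)$-chain from every point in a ball of definite radius
about its first plaque. These words are uniformly equicontinuous on such balls.

The counting below is the argument by which Wood \cite{W} showed that graphs of
bounded degree have unbounded queue number.

\step{Proof of Theorem \ref{coarse}.}
Let $\Gamma$ be a trivalent graph made from a cycle of length $2m$ and a perfect
matching, with multiple edges allowed. Such a graph has at most $2m\,3^{2m}$ closed
walks of length $2m$. So there are at least $(2m-1)!!/(2m\,3^{2m})$ isomorphism
classes, a number that grows faster than any exponential in $m$.

Embed $\Gamma$ in $S^p$. Assemble a regular neighborhood $H$ from isometric copies of
one Y-shaped piece, with a product metric near $\partial H$. Attach a collar with
metric $dr^2+\phi(r)^2g_{\partial H}$, where $\phi$ rises slowly from $1$ to a large
constant. Fill in the complement of $H$ with a metric scaled by that constant. This
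gives metrics on $S^p$ with geometry bounded independently of $\Gamma$. The vertices
of $\Gamma$ are uniformly separated, and its edges have bounded length. Insert these
balloons in $L$ so that every $\Gamma$ occurs in every member of a countable base of
neighborhoods of the ends.

Suppose such a neighborhood embeds coarsely in a leaf, with $q=1$. Assign to each
vertex a $1$-plaque containing its image. There is an $r$, independent of $\Gamma$,
such that at most $r$ vertices have the same plaque and adjacent vertices have
plaques joined by a $1$-chain of length at most $r$. The part of the domain of
$h_{ba}$ used by $1$-chains is relatively compact, so it lies in finitely many
intervals on which $h_{ba}$ is strictly monotone. Hence there are $k$ strictly
monotone partial maps of $\R$, independent of $\Gamma$, such that the plaques of any
two adjacent vertices are related by one of them.

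Number the vertices in the order of their plaques. There are at most $2^{2m}$ ways to
say which vertices share a plaque. The partial map that a monotone map induces on the
plaques used is determined by its domain, range and direction, so there are at most
$2\cdot4^{2m}$ possibilities for each. Given these data, each vertex has at most $kr$
candidates for its three neighbors. This bounds the number of isomorphism classes by
$2^{2m}(2\cdot4^{2m})^k(kr)^{6m}$, a contradiction for large $m$. \qed

\section{Balloons modeled on products of trees}\label{trees}

We now prove Theorem \ref{main}(b), using two lemmas proved in Section \ref{lemmas}.
Products of trees serve as obstructions to proper group actions in \cite{BKK}. Our
last step adapts the proof of Conner and Floyd \cite{CF} that an involution of a
closed manifold of positive dimension cannot have exactly one fixed point.

\step{The balloons.}
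Fix integers $n,s,t\ge2$. For $1\le i\le n$, let $T_i$ be the rooted binary tree of
depth $d_i=2^{n-i}t$. Call its vertices of depth $d_i$ {\bf tips}. Let $\Pi$ be the
cube complex $T_1\times\dots\times T_n$.

Take the oriented connected sum of copies of $S^p$ along the $1$-skeleton of $\Pi$.
Represent the boundaries of the squares by disjoint circles, and perform surgery on
them with framings compatible with a spin structure. Call the result the {\bf body}.
It bounds a $(p+1)$-dimensional handlebody with one handle for each vertex, edge and
square. By induction on $n$, the complex $\Pi$ contains a collapsible $2$-complex that
includes all its edges. After cancelling these handles, a ball with $2$-handles
remains. Since $p\ge4$, the attaching link is trivial, and the spin structure makes
the framings trivial. So the body is a connected sum of copies of
$S^2\times S^{p-2}$, with at least one copy if $n\ge3$.

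For fixed $n$, we can assemble the body and its metric from finitely many kinds of
pieces. It is then coarsely quasi-isometric to $\Pi$, with constants depending only on
$n$. The part lying over a product of subtrees is simply connected, because the
circles have codimension at least three.

Color the vertices of $\Pi$ so that distinct vertices at distance at most $s$ have
different colors, using a number of colors that depends only on $n$ and $s$. Let
$\omega=(\omega_1,\dots,\omega_n)$, where $\omega_i$ is a function from the tips of
$T_i$ to $\{0,1\}$. The {\bf mark} of a vertex $x$ consists of its color and the value
$\omega_i(x_i)$, where $i$ is the least index such that $x_i$ is a tip. If there is no
such index, we use the value $0$. Number the possible marks $1,\dots,J$, and put
$$b_j=s^{J+j},\qquad\rho_1=s^{2J+1},\qquad\rho_2=s^{2J+2},\qquad\rho_3=s^{2J+3}.$$

Scale the body by a factor $\ell=\ell(n,s)\ge\rho_3$, so large that its curvature is
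small and its balls of radius $\rho_3$ are nearly Euclidean. In the piece of each
vertex $x$, attach a tube $S^{p-1}\times[0,\rho_3]$ of unit width. End the tube in a
round sphere of radius $b_j$, where $j$ is the mark of $x$. This sphere is the
{\bf head} of $x$. Attach one more unit tube, of length $t$, far from the others, to
serve as the neck.

These balloons, one for each $(n,s,t,\omega)$, have uniformly bounded geometry. Insert
them all along a ray of $L_0$, as in Section \ref{codimone}. This gives a metric $g$ on
$L$ with the growth type of $g_0$.

\begin{lem}\label{cube}
Given $n$ and $k$, the following holds for large $t$. Let $f_\omega(x)\in\{1,\dots,k\}$
be any function of $\omega$ and the vertex $x$ of $\Pi$. Then there are tips
$a_i\in T_i$, and elements $\omega^\alpha$ indexed by $\alpha\in\{0,1\}^n$, such that
\begin{enumerate}
\item $\omega_i^\alpha(a_i)=\alpha_i$ for all $i$;
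\item if $x\in I_1\times\dots\times I_n$ and $x_i$ is the root, then
$f_{\omega^\alpha}(x)$ does not depend on $\alpha_i$.
\end{enumerate}
Here $I_i$ is the path from the root to $a_i$.
\end{lem}

Suppose that $(L,g)$ is quasi-isometric to a leaf of a foliation of codimension $q$,
and identify the two. Distances between plaques refer to $g$, while $|P-P'|$ is their
distance as points of $\R^q$. There is a constant $C$ with these properties: each
$3$-plaque of $L$ has diameter at most $C$; each unit ball meets at most $C$ of them;
and for $r=1,2$, two $r$-plaques at distance at most $\rho$ are joined by an $r$-chain
of length at most $C(\rho+1)$. Put $n=q+1$.

\begin{lem}\label{rigid}
Let $s$ be sufficiently large. For every $R$ there is an $\epsilon>0$ such that the
following holds for all large $t$. Let $P,P'$ be $3$-plaques, each within distance $R$
of a head of some balloon with parameters $n,s,t$.
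\begin{enumerate}
\item[(a)] The word of a closed $3$-chain at $P$ of length at most $R$ is the identity
on the $\epsilon$-ball about $P$.
\item[(b)] If $P$ is a $1$-plaque meeting a head of mark $j$ and $|P-P'|<\epsilon$, then
$P'$ is a $2$-plaque within distance $\rho_1$ of a head of mark $j$.
\end{enumerate}
\end{lem}

\step{Proof of Theorem \ref{main}(b).}
For each $\omega$ and $x$, choose a $1$-plaque $P(\omega,x)$ meeting the head of $x$.
For $x,x'$ in a common cube of $\Pi$, choose a $1$-chain from $P(\omega,x)$ to
$P(\omega,x')$ of length at most $C'\ell$. Here $C'\ge2C$ depends only on $C$ and $n$.
Fix $s$ so large that Lemma \ref{rigid} applies, and that distinct heads of a balloon
at distance at most $10CC'\ell$ have different colors. Take $\epsilon$ from the lemma
for $R=100CC'\ell$.

We choose $\epsilon\gg\epsilon'\gg\delta_1\gg\delta_2\gg\eta$ in this order. Each is
small in terms of the preceding ones and the moduli of continuity of the words of
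length at most $R$. None depends on $t$.

\step{A cube of balloons.}
Partition the transversals into finitely many sets of diameter less than $\eta$. Let
$f_\omega(x)$ record the set containing $P(\omega,x)$ and the words of the chosen chains
starting there, indexed by the color of $x'$. The number of values does not depend on
$t$. Take $t$ large and apply Lemma \ref{cube}.

Let $Y=\prod[-d_i,d_i]$. Triangulate its unit cubes without new vertices, symmetrically
under the coordinate reflections. To a vertex $\xi$ associate the vertex $x(\xi)$ of
$\prod I_i$ with depths $|\xi_i|$. Call $\alpha$ allowed at $\xi$ if $\alpha_i=1$ when
$\xi_i>0$ and $\alpha_i=0$ when $\xi_i<0$. By the lemma, $f_{\omega^\alpha}(x(\xi))$ is the
same for all allowed $\alpha$. Put $P_\xi=P(\omega^\alpha,x(\xi))$ for one of them.

Each edge from $\xi$ to $\xi'$ now has a well-defined word $e_{\xi'\xi}$. It comes from a
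$1$-chain that starts within $\eta$ of $P_\xi$ and ends within $\eta$ of $P_{\xi'}$. For
each simplex, some $\alpha$ is allowed at all its vertices. So, with $e_{\xi\xi}={\rm id}$,
Lemma \ref{rigid}(a) gives
\begin{equation}\label{cocycle}
e_{\xi''\xi'}\,e_{\xi'\xi}=e_{\xi''\xi}\quad\text{on the $\epsilon/2$-ball about }P_\xi
\end{equation}
for vertices of a common simplex. The heads belonging to $\xi$ and $-\xi$ have the same
color. For $\xi\in\partial Y$ they have different marks.

\step{Matches.}
A {\bf match} at $\xi$ is the word $w$ of a $3$-chain from $P_\xi$, of length at most
$3C'\ell$, whose {\bf error} $|w(P_\xi)-P_{-\xi}|$ is less than $\epsilon$. We identify two
matches with the same value at $P_\xi$. By Lemma \ref{rigid}(a), they agree on the
$\epsilon$-ball about it.

By Lemma \ref{rigid}(b), the plaque $w(P_\xi)$ lies within $\rho_1$ of a head with the mark
belonging to $-\xi$. By the choice of $s$, this head is the one belonging to $\xi$. Two
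facts follow. There are no matches at vertices of $\partial Y$. And every match is
represented by a $2$-chain of length at most $C'\ell$. We always use such representatives.

If the error of $w$ is small enough, then $w^{-1}$ is a match at $-\xi$, and
$e_{-\xi',-\xi}\,w\,e_{\xi\xi'}$ is a match at each neighbor $\xi'$. We call the latter the
transport of $w$. The errors of these matches tend to $0$ with $\eta$ and the error of $w$.
Transport commutes with inversion. By (\ref{cocycle}), transport back and forth along an
edge, or around a triangle, is trivial.

Let $\hat Y$ be the following finite complex. Its vertices are the pairs $(\xi,w)$ such that
$w$ and $w^{-1}$ have errors less than $\delta_1$. Its simplices are the sets of vertices
over a simplex of $Y$ that are related by transport. It has the involution
$\tau(\xi,w)=(-\xi,w^{-1})$. If both errors at a vertex are less than $\delta_2$, its star
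maps isomorphically onto the star of an interior vertex of $Y$. So the union $O$ of the open
stars of these vertices is a $\tau$-invariant $n$-manifold.

\step{A coincidence set.}
Glue the sets $\St(\xi)\times\R^q$ by the maps $e_{\xi'\xi}$ as in Section \ref{closing},
with the $\epsilon'$-balls about the $P_\xi$ as the smaller neighborhoods and $1/(n+1)$ as
the threshold for heaviness. We get a Hausdorff space $E\to Y$ whose part over $\St(\xi)$ is
an open subset of $\St(\xi)\times\R^q$. In this chart each fiber lies in a small ball about
$P_\xi$, and contains a ball of radius independent of $\eta$.

By induction over skeleta, using convexity of balls, $E$ has a section $\sigma$ with
$\sigma(\xi)=P_\xi$. We can arrange that its distance from $P_\xi$ over $\St(\xi)$ tends to
$0$ with $\eta$, uniformly in $\xi$ and $t$.

Let $\mathcal E$ be the space of triples $(\hat b,u,u')$, where $\hat b\in\hat Y$ lies over
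$b\in Y$, $u\in E_b$ and $u'\in E_{-b}$. Extend $\tau$ to $\mathcal E$ by exchanging $u$ and
$u'$. Over the open star of $(\xi,w)$, consider the equation $u'=w(u)$ in the charts of $\xi$
and $-\xi$. By the definition of transport, these equations agree on overlaps. They define a
closed $\tau$-invariant set $\mathcal D\subset\mathcal E$, which over $O$ is a locally flat
submanifold of codimension $q$.

The section $\hat\sigma(\hat b)=(\hat b,\sigma(b),\sigma(-b))$ is equivariant. The set
$\Sigma=\hat\sigma^{-1}(\mathcal D)$ is compact, and it lies in $O$ because
$\eta\ll\delta_2$. A fixed point of $\tau$ is a vertex $(0,w)$. It belongs to $\Sigma$ only if
$w(P_0)=P_0$, that is, only if it is $\hat0=(0,{\rm id})$. Delete the other fixed points from
$O$.

Over $O\sm\{\hat0\}$ the involution is free. Pull back the mod $2$ Thom class of
$\mathcal D/\tau$ by $\hat\sigma$. We obtain a class $c$ of degree $q$ on
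$(O\sm\{\hat0\})/\tau$, supported on $\Sigma/\tau$. Remove a small open symmetric ball about
$\hat0$ from $O$ and divide by $\tau$. The result is a $(q+1)$-manifold with boundary
$\R P^q$, on which $c$ has compact support. Hence $c$ vanishes on the fundamental class of
this boundary.

Near $\hat0$, however, $\mathcal D$ is the zero set of the odd function $u'-u$. So the
restriction of $c$ to $\R P^q$ is the mod $2$ Euler class of the sum of $q$ tautological line
bundles, which is not zero. This contradiction proves the theorem. \qed

\section{Proofs of two lemmas}\label{lemmas}

The first proof is an iterated pigeonhole argument, in the spirit of Shelah's cube lemma
\cite{Sh}.

\step{Proof of Lemma \ref{cube}.}
Put $N_i=2^{d_i}$. Given tips $a_1,\dots,a_j$ and functions $\omega_{j+1},\dots,\omega_n$, a
$j$-cube is a family $\omega^\alpha$, $\alpha\in\{0,1\}^j$, with these last $n-j$ components
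and the following properties for each $i\le j$. First, $\omega^\alpha_i(a_i)=\alpha_i$. Second,
$f_{\omega^\alpha}(x)$ is independent of $\alpha_i$ whenever $x_i$ is the root and
$$x\in I_1\times\dots\times I_j\times T_{j+1}\times\dots\times T_n .$$
We show that for every $\omega_{j+1},\dots,\omega_n$, a $j$-cube exists for all but a fraction
$p_j$ of the $(a_1,\dots,a_j)$, where $p_j\to0$ as $t\to\infty$. Clearly $p_0=0$, and the case
$j=n$ is the lemma.

Fix $\omega_{j+1},\dots,\omega_n$. By Markov's inequality, for all but a fraction $2p_{j-1}$ of
the $(a_1,\dots,a_{j-1})$, at least half of the $2^{N_j}$ functions $\omega_j$ admit a
$(j-1)$-cube. Fix such tips, and choose a cube for each such $\omega_j$. Record the values of $f$
for all its members on
$$I_1\times\dots\times I_{j-1}\times\{{\rm root}\}\times T_{j+1}\times\dots\times T_n .$$
There are at most $2^{m_j}$ records, where
$$m_j=2^{j-1}\log_2k\,\prod_{i<j}(d_i+1)\prod_{i>j}2N_i .$$
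So at least $2^{N_j-m_j-1}$ functions $\omega_j$ share a record. They can all agree at no more
than $m_j+1$ tips. At any other tip $a_j$, two of them take the values $0$ and $1$, and their
cubes together form a $j$-cube.

We may therefore take $p_j=2p_{j-1}+(m_j+1)/N_j$. Since $\sum_{i>j}d_i=d_j-t$, the last term is
$O(t^n2^{-t})$. \qed

\step{Proof of Lemma \ref{rigid}.}
(a) For large $t$, a loop tracing the chain stays in the balloon and its neck. The tubes, the
heads, and the parts of the body over products of subtrees are simply connected. So the loop
contracts in a ball whose radius is bounded independently of $t$ and $\omega$. The chain therefore
contracts in the nerve of the $3$-plaques that meet this ball.

This nerve has boundedly many vertices, so boundedly many elementary homotopies suffice. Each uses
a relation $h_{cb}h_{ba}=h_{ca}$ for three $3$-plaques with a common point. Such a relation holds
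on a ball of definite radius, since $U_a(3)$ is relatively compact in $U_a$. Equicontinuity now
gives (a).

(b) Let $v(P,\rho)$ be the volume of the $\rho$-ball about a point of $P$. The constants
$C_1,C_2$ below do not depend on $s$ or $t$.

For small $\epsilon$, the plaque $P'$ is a $2$-plaque, and each $2$-chain from $P'$ of length at
most $C(\rho_3+1)$ has the same word as a $3$-chain from $P$. If two of these $3$-chains have the
same end, so do the $2$-chains, by (a) with a larger $R$. Thus no more plaques are reached from
$P'$ by such $2$-chains than from $P$ by $3$-chains of the same length. The same is true with $P$
and $P'$ exchanged. Bounded geometry converts these counts into volumes:
$$v(P',\rho)\le C_1v(P,C_1\rho),\qquad v(P,\rho)\le C_1v(P',C_1\rho)\qquad(1\le\rho\le\rho_3).$$

Since $\rho_3\le b_1^p/s$, the tube under a head has small volume compared with any head. So for
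large $s$, the volume $v(P,\rho)$ is comparable to $b_j^p$ when $\rho_1/C_1\le\rho\le C_1\rho_2$.
Therefore
$$v(P',\rho_1)\ge b_j^p/C_2,\qquad v(P',\rho_2)\le C_2b_j^p .$$

If the $\rho_1$-ball at $P'$ met the body, then $v(P',\rho_2)$ would be at least a constant times
$\rho_2^p$. For large $s$ this contradicts the second inequality. So the ball lies in one tube and
at most one head. By the first inequality it meets a head, of some mark $j'\ge j$. The
$\rho_2$-ball contains this head, so the second inequality gives $j'\le j$. \qed

\end{document}
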